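\documentclass[a4paper]{article}

\usepackage{amsmath}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cjt}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\p}{\partial}
\newcommand{\ve}{\epsilon}
\newcommand{\al}{\alpha}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\hQ}{\hat Q}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\ord}{\operatorname{ord}}

\newenvironment{prf}{\noindent {\it Proof} \ }{\hfill $\Box$\medskip}
\newenvironment{prfof}[1]{\noindent {\it Proof of #1} \ }{\hfill $\Box$\medskip}

\begin{document}

\title{Quantization of Semisimple Bihamiltonian Hierarchies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

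\begin{abstract}
We prove that the integrable hierarchy of any deformed semisimple bihamiltonian
structure of hydrodynamic type can be quantized near every point where its central
invariants do not vanish. The same holds for Hamiltonian hierarchies with
non-degenerate dispersion that have no second Poisson bracket.
\end{abstract}

\section{Introduction}
A semisimple bihamiltonian structure of hydrodynamic type is a pair
$(\omega_1,\omega_2)$ of compatible Dubrovin--Novikov brackets whose contravariant
metrics have the form
$$
g_1^{ij}=f^i(r)\,\delta^{ij},\qquad g_2^{ij}=r^if^i(r)\,\delta^{ij}
$$
in coordinates $r^1,\dots,r^n$ with pairwise distinct values. Liu and Zhang \cite{LZ}
showed that its quasitrivial dispersive deformations are determined by $n$ functions
$c_1(r^1),\dots,c_n(r^n)$, now called the central invariants. They conjectured that
all deformations are quasitrivial and that all choices of the functions occur. The
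first conjecture was proved in \cite{DLZ} and the second in \cite{CPS}. Each
deformation carries an integrable hierarchy, with commuting Hamiltonians
\begin{equation}\label{hier}
Q_h=\int h(u)\,dx+\ve^2Q_h^{[1]}+\ve^4Q_h^{[2]}+\cdots
\end{equation}
labelled by the solutions $h$ of a linear system. The KdV, Camassa--Holm and
Drinfeld--Sokolov hierarchies belong to this class, and so do the hierarchies of
semisimple Gromov--Witten theories.

We ask whether these hierarchies remain integrable after quantization. In Darboux
coordinates $u^1,\dots,u^n$ of the first bracket the quantum fields are free bosons,
$$
u^\al(x)\,u^\beta(x')\sim\frac{\hbar\,\eta^{\al\beta}}{(x-x')^2},
$$
and the Poisson bracket of local functionals is replaced by a commutator that includes
all multiple contractions. The Hamiltonians (\ref{hier}) then cease to commute. Already
for $n=1$, $\eta=1$ and $\ve=0$ one has
\begin{equation}\label{anom}
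\Big[\int f(u)\,dx,\int g(u)\,dx\Big]
=\frac{\hbar}{24}\int\big(f'''g''''-f''''g'''\big)u_x^3\,dx+O(\hbar^2).
\end{equation}
A \emph{quantization} of the hierarchy is a family of local functionals
$\hQ_h=Q_h+O(\hbar)$ that commute to all orders in $\hbar$. The precise definition is
given in Section \ref{sec-2}.

Quantizations are known when there is additional structure. The dispersionless KdV
hierarchy is quantized by free fermions \cite{Po,El,Du}; see \cite{W} for a treatment
in the Heisenberg vertex algebra. Feigin and Frenkel \cite{FF} used screening operators
to quantize the Drinfeld--Sokolov hierarchies with respect to their second bracket.
The most general construction known to us is the quantum double ramification hierarchy
of Buryak and Rossi \cite{BR}, see also \cite{BDGR,BH}. It starts from a cohomological
field theory. In the semisimple homogeneous case it thus concerns the pencils of
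Frobenius manifolds, with all central invariants equal to the same constant. A general
flat pencil, or a non-constant central invariant, is outside its scope.

Our main results are the following two theorems.

\begin{thm}\label{main1}
Consider any deformation of a semisimple bihamiltonian structure of hydrodynamic type,
and a point at which none of its central invariants vanishes. In a neighbourhood of
this point its hierarchy admits a quantization with respect to the first bracket. The
same is true for every bracket of the pencil whose metric is non-degenerate at the
point.
\end{thm}

The coefficients of $\hQ_h$ are smooth functions, defined on one neighbourhood for all
orders in $\ve$ and $\hbar$, and no negative powers of $\ve$ or $\hbar$ occur. The
second bracket is needed only to produce the classical hierarchy. Call a Hamiltonian
hierarchy \emph{non-degenerate} if each of its $n$ characteristic families has non-zero
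third order dispersion (Definitions \ref{def-h} and \ref{def-nd}).

\begin{thm}\label{main2}
A Hamiltonian hierarchy admits a quantization in a neighbourhood of every point at
which it is non-degenerate.
\end{thm}

By \cite{CPS} every semisimple structure has a deformation with $c_1=\dots=c_n=1$.
Quantizing it and putting $\ve=0$, we obtain

\begin{cor}
The dispersionless hierarchy of every semisimple bihamiltonian structure of
hydrodynamic type admits a quantization in a neighbourhood of every point.
\end{cor}

The remaining case, where some central invariant vanishes at the point but the
deformation is not trivial, is not settled here.

The proof does not compute obstructions. A rescaling joins the hierarchy to $n$
uncoupled KdV hierarchies, whose quantization is known from \cite{BR}. We show that the
velocity of this path is given, up to a Miura transformation, by a bilinear expression
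in the conserved densities and their currents. That expression makes sense in the
quantum theory and preserves commutativity there, so the path can be lifted. We lift it
for the Taylor series at each point, and then show that the results fit together.

The bilinear expressions come from physics. They are the boost and bilocal deformations
of Bargheer, Beisert and Loebbert \cite{BBL} and the generalized $T\bar T$ deformations
of Smirnov and Zamolodchikov \cite{SZ}. The idea that they sweep out the space of
integrable systems is put forward in \cite{DDY}, and a low order instance for KdV is
Kodama's normal form \cite{Ko}. The passage from Taylor series to functions follows the
formal geometry of Gelfand and Kazhdan \cite{GK}.

Section \ref{sec-2} recalls the quantum bracket, and Section \ref{sec-3} introduces
formal hierarchies and their cocycles. The main theorems are proved in Section
\ref{sec-4}, and Section \ref{sec-5} contains examples.

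\section{Local functionals and the quantum bracket}\label{sec-2}

Let $U\subset\R^n$ be a domain with coordinates $u^\al$ and a constant non-degenerate
metric $\eta$. Repeated Greek indices are summed. Put
$$
\A=C^\infty(U)[u^\al_k\mid k\ge1],\qquad u^\al_0=u^\al,\qquad
\p=\sum_{k\ge0}u^\al_{k+1}\frac{\p}{\p u^\al_k}.
$$
The space of local functionals is $\F=\A/(\p\A+\R)$, and the class of $a$ is denoted by
$\int a$. We use formal series in $\ve^2$ and $\hbar$, with
$$
\deg u^\al_k=k,\qquad \deg\ve^2=\deg\hbar=-2 .
$$
Let $\A_d\subset\A$ be the subspace of elements with $d$ derivatives. The component in
$\A_0$ is called the \emph{derivative-free part}.

The products $a_{(j)}b$ of the Heisenberg vertex algebra are given by Wick's formula
$$
\sum_{j\in\mathbb Z}\frac{a_{(j)}b}{x^{j+1}}=\mu\,(e^{x\p}\otimes1)
\exp\Big(\hbar\sum_{k,l\ge0}\eta^{\al\beta}\frac{(-1)^k(k+l+1)!}{x^{k+l+2}}
\frac{\p}{\p u^\al_k}\otimes\frac{\p}{\p u^\beta_l}\Big)(a\otimes b),
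$$
where $\mu$ is the multiplication. For $A=\int a$ and $B=\int b$ we write
\begin{equation}\label{ops}
a*b=a_{(-1)}b,\qquad D_Ab=\hbar^{-1}a_{(0)}b,\qquad [A,B]=\int D_Ab .
\end{equation}
At each order in $\hbar$ these are bidifferential operators, so the vertex algebra
identities \cite{Kac} remain valid for smooth coefficients. We need the following ones.
\begin{itemize}
\item $[\ ,\,]$ is a Lie bracket, and $A\mapsto D_A$ is a representation by derivations
of the product $*$ that commute with $\p$.
\item $\p$ is a derivation of $*$. Moreover $1*a=a$ and $\int a*b=\int b*a$.
\item $\p/\p u^\al$ is a derivation of all the operations (\ref{ops}). The product $*$
has degree $0$, and the other two operations have degree $1$.
\end{itemize}
Modulo $\hbar$ we have $a*b=ab$, and $D_A$ is the Hamiltonian vector field of $A$ for
the Poisson operator $\eta^{\al\beta}\p$. We call these the \emph{classical}
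operations. In both the classical and the quantum case
\begin{equation}\label{Du}
D_Au^\al=\eta^{\al\beta}\,\p\,\frac{\delta A}{\delta u^\beta},\qquad D_{\int u^\al}=0 .
\end{equation}

\begin{lem}\label{inv}
For $d\ge2$ there is an operator $\p^-:\A_d\to\A_{d-1}$ with $\p^-\p=1$ which is a
differential operator in $u$ with constant coefficients.
\end{lem}
\begin{prf}
Write $\p=\p'+\p''$ with $\p''=u^\al_1\,\p/\p u^\al$. The operator $\p'$ is injective on
polynomials of positive degree in the variables $u^\al_k$, $k\ge1$, and preserves the
number of factors. Choose a left inverse $L$ that also preserves this number, and extend
it linearly over $C^\infty(U)$. Then $L\p=1+L\p''$ on $\A_{d-1}$. Since $L\p''$ increases
the number of factors, it is nilpotent, and we take $\p^-=(1+L\p'')^{-1}L$.
\end{prf}

The operator $\sigma=1-\p\p^-$ kills total derivatives. It therefore assigns a density
$\sigma A$ to every functional $A$ whose terms have at least two derivatives.

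Let $r^1,\dots,r^n$ be curvilinear coordinates that are orthogonal for $\eta$, and let
$U$ be a coordinate box. Denote by $\HH$ the space of functions $h$ with
\begin{equation}\label{lin}
\operatorname{Hess}_\eta h\,\Big(\frac{\p}{\p r^i},\frac{\p}{\p r^j}\Big)=0,\qquad i\ne j .
\end{equation}
The functionals $\int h$, $h\in\HH$, Poisson commute and generate diagonal flows
$r^i_t=V^ir^i_x$, where $V^i$ are the eigenvalues of the Hessian. A solution of
(\ref{lin}) can be prescribed arbitrarily on the coordinate lines through any point
\cite{Dar,Ts}.

\begin{dfn}\label{def-h}
A Hamiltonian hierarchy is a linear map $h\mapsto Q_h$ from $\HH$ to the elements of
degree $0$ in $\F[[\ve^2]]$, such that $Q_h=\int h+O(\ve^2)$ and the $Q_h$ commute
classically. A quantization of it is a linear map $h\mapsto\hQ_h$ to the elements of
degree $0$ in $\F[[\ve^2,\hbar]]$ such that
$$
\hQ_h=Q_h+O(\hbar),\qquad[\hQ_f,\hQ_g]=0\quad\text{for all } f,g,h\in\HH .
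$$
\end{dfn}

This is the notion of quantization used in \cite{W}. Buryak and Rossi work on the
circle, where the kernel $x^{-2}$ in Wick's formula is replaced by
$1/(4\sin^2\frac x2)$. The two kernels differ by a regular even function, so the two
commutators are related by a change of normal ordering, cf.\ \cite{vIR}.

The only quantum hierarchy that we take from the literature is the following one.

\begin{prop}[\cite{BR}]\label{qkdv}
Let $n=1$, $\eta=\pm1$ and $\kappa\in\R$. There are commuting polynomial functionals
$\hat H_k$, $k\ge1$, of degree $0$ with derivative-free parts $\int u^k/k!$ such that
$$
\hat H_1=\int u,\qquad \hat H_3=\int\Big(\frac{u^3}{6}+\kappa\ve^2u_1^2\Big),\qquad
\frac{\p\hat H_{k+1}}{\p u}=\hat H_k .
$$
The functional $\hat H_k$ is homogeneous of weight $2k$ if $\wt u_l=l+2$, $\wt\hbar=2$
and $\wt\ve=0$.
\end{prop}
\begin{prf}
For the trivial cohomological field theory, \cite{BR} gives densities $G_d$, $d\ge-1$,
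with terms of degree $\le0$. They satisfy $\p G_{d+1}/\p u=G_d$, their integrals commute
on the circle, and the degree $0$ part of $\int G_1$ is $\int(u^3/6-\ve^2u_1^2/24)$.
After $-i\hbar$ is renamed $\hbar$, the top degree part of the commutator on the circle
is (\ref{ops}). So the degree $0$ parts $\hat H_{d+2}$ of the $\int G_d$ commute.

A term of $G_d$ with $m$ fields and the factor $\ve^{2j}\hbar^{g-j}$ is an integral of
$\lambda_j\psi^d$ over a double ramification cycle of dimension $2g-2+m$. Hence
$2g-2+m=d+j$. In degree $0$ the term has $2g$ derivatives, so its weight is $2(d+2)$.
It remains to replace $\ve^2$ by $-24\kappa\ve^2$ and $\hbar$ by $\eta\hbar$.
\end{prf}

\section{Formal hierarchies and bilocal cocycles}\label{sec-3}

Fix a point $v\in U$ and put $y=u-v$. Assign the weights
$$
\wt y^\al_k=k+2,\qquad \wt\hbar=2,\qquad\wt\ve=0 .
$$
Taylor expansion at $v$ maps $\A$ and $\F$ to the weight completions $\A_\infty$ and
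$\F_\infty$ of the spaces of polynomials and of polynomial functionals in $y$. The weight
of a series is the least weight of its terms. The operations $*$, $D$, $\p$ and $\p^-$
change the total weight by $0$, $-3$, $1$ and $-1$ respectively. We write $\ord h$ for the
order of vanishing of a function or a series $h$ at $y=0$.

Let $w^1,\dots,w^n$ be orthonormal linear combinations of the $y^\al$ such that $dw^i$ is
proportional to $dr^i$ at $v$. By (\ref{lin}), the lowest term of any $h\in\HH$ is a
combination of pure powers of the $w^i$, and every pure power occurs in this way.

A polynomial functional has \emph{type} $m=(m_1,\dots,m_n)$ if it is homogeneous of degree
$m_i$ in $w^i$ and its derivatives, for each $i$. The types of $w^1,\dots,w^n$ are denoted
by $e_1,\dots,e_n$. In discussing types we put $\ve=1$, since the power of $\ve$ is
determined by the degree.

\begin{lem}\label{cubic}
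Let $Q$ be a Hamiltonian hierarchy, and let $h_i\in\HH$ have the lowest term $(w^i)^3/6$,
$i=1,\dots,n$. Then there are constants $\kappa_i$ such that
$$
Q_{h_i}=\int\Big(\frac{(w^i)^3}{6}+\kappa_i\ve^2(w^i_1)^2\Big)+\text{terms of weight}>6 .
$$
\end{lem}
\begin{prf}
The terms of weight $\le6$ in $Q_{h_j}$ are $\int(w^j)^3/6$ and a quadratic form
$\ve^2\sum_{k,l}C^j_{kl}\int w^k_1w^l_1$. For $i\ne j$ consider the cubic terms of weight
$9$ in $[Q_{h_i},Q_{h_j}]$. The flow of $\int(w^i)^3/6$ applied to $C^j$ gives a non-zero
multiple of $\sum_lC^j_{il}\int w^iw^i_1w^l_2$. These functionals are non-zero and have the
types $2e_i+e_l$. The remaining terms have the types $2e_j+e_l$. Hence $C^j_{il}=0$ for all
$i\ne j$ and all $l$.
\end{prf}

\begin{dfn}\label{def-nd}
The hierarchy is non-degenerate at $v$ if the $h_i$ can be chosen so that all $\kappa_i$
are non-zero.
\end{dfn}

This is an open condition on $v$, and we assume it from now on. Let $H_{i,k}$, $k\ge1$, be
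the classical KdV Hamiltonians in the variable $w^i$ with the constant $\kappa_i$, that is,
the functionals of Proposition \ref{qkdv} at $\hbar=0$. Recall that for $k\ge2$ the
linearized flow of $H_{i,k}$ is a non-zero multiple of $w^i_t=w^i_{2k-3}$.

We use the symbols of Gelfand and Dickey \cite{GD}. Replace the $k$-th derivative of each
field by the $k$-th power of a variable $\xi$, and symmetrize. This identifies the space of
functionals of type $m$ with
$$
\F_m=S_m/(P).
$$
Here $S_m$ is the ring of polynomials in $n$ groups of $m_1,\dots,m_n$ variables that are
symmetric in each group, and $P$ is the sum of all the variables. Let $p_{i,l}$ be the
$l$-th power sum of the $i$-th group. For $k\ge2$, the quadratic part of $H_{i,k}$ acts on
$\F_m$ as multiplication by a non-zero multiple of $p_{i,2k-3}$. The higher parts of
$H_{i,k}$ increase the number of fields.

Let $I_m\subset\F_m$ be the ideal generated by the odd power sums, and put
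$$
\rho(m)=\sum_i\lceil m_i/2\rceil .
$$
The $p_{i,l}$ with $l\le m_i$ generate $S_m$ freely. When an odd power sum is expressed
through them, each monomial contains an odd one. Therefore
\begin{equation}\label{ci}
\text{$\F_m$ is a polynomial ring, and $I_m$ is generated by $\rho(m)-1$ of its variables.}
\end{equation}
The types with $\rho=1$ are $e_i$ and $2e_i$. The functionals of these types are spanned by
the lowest parts, in the number of fields, of the $H_{i,k}$.

\begin{prop}\label{lead}
For $h\in\HH$ we have $\wt Q_h\ge2\ord h$. If $h$ has the lowest term $(w^i)^k/k!$ with
$k\ge1$, then the part of weight $2k$ of $Q_h$ is $H_{i,k}$. If $h$ is affine, then
$Q_h=\int h$.
\end{prop}
\begin{prf}
Let $F$ be a homogeneous functional that commutes with all $H_{i,3}$. Its components with
the fewest fields are killed by all $p_{i,3}$. If $\rho(m)\ge2$, some $p_{i,3}$ is non-zero
in the domain $\F_m$. So these components have $\rho=1$ and can be removed by subtracting a
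combination of the $H_{i,k}$. By induction, $F$ is such a combination. In particular $F$ is
determined by its derivative-free part.

By Lemma \ref{cubic} this applies to the lowest weight part of $Q_h$, which gives the first
two claims. For affine $h$ apply it to $Q_h-\int h$, using (\ref{Du}).
\end{prf}

Let $\HH_v\subset\R[[y]]$ be the closure of the space of Taylor series of the elements of
$\HH$. It has a topological basis formed by $1$ and series
$$
a_{i,k}=(w^i)^k/k!+\cdots,\qquad k\ge1,
$$
which we normalize so that they contain no other pure powers of the $w^j$. Then
$a_{i,1}=w^i$. By Proposition \ref{lead} the map $Q$ extends by continuity to $\HH_v$. We
call the result the \emph{formal hierarchy} at $v$. Up to any given order, $a_{i,k}$ is
locally in $v$ a combination of finitely many fixed elements of $\HH$ with coefficients
smooth in $v$. So $a_{i,k}$ and $Q_{a_{i,k}}$ depend smoothly on $v$. Here and below,
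smoothness of a series means smoothness of each coefficient.

\begin{dfn}
A lift of the formal hierarchy is a continuous linear map $h\mapsto\hQ_h$ from $\HH_v$ to the
elements of degree $0$ in $\F_\infty[[\ve^2,\hbar]]$ such that $\hQ_h=Q_h+O(\hbar)$,
$\wt\hQ_h\ge2\ord h$, and $\hQ_h=\int h$ for affine $h$.
\end{dfn}

The values of a lift are not required to commute. The following constructions apply to any
lift, and also to $Q$ itself with the classical operations. For $a,b,f,g\in\HH_v$ put
$$
q_a=a+\sigma\Big(\hQ_a-\int a\Big),\qquad D_f=D_{\hQ_f},\qquad B(f,g)=[\hQ_f,\hQ_g].
$$
Thus $q_a$ is a density of $\hQ_a$, and $q_1=1$. Since $\int f$ and $\int b$ commute
classically, the part of $D_fq_b$ with one derivative equals $\p\Omega^0_{f,b}$ for a unique
$\Omega^0_{f,b}\in\R[[y]]$ without constant term. Define the \emph{current}
$$
\Omega_{f,b}=\Omega^0_{f,b}+\p^-\big(D_fq_b-\p\Omega^0_{f,b}\big).
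$$
Then
\begin{equation}\label{cur}
D_fq_b=\p\Omega_{f,b}+\sigma B(f,b).
\end{equation}
The \emph{bilocal map} of a pair $a,b$ is
\begin{equation}\label{bil}
Z_{a\wedge b}(f)=\int\big(q_a*\Omega_{f,b}-q_b*\Omega_{f,a}\big).
\end{equation}
The order of $a\wedge b$ is $\ord a+\ord b$. By linearity and continuity we obtain $Z_\Phi$
for every $\Phi$ in the completed exterior square $\bigwedge^2\HH_v$. Any such $\Phi$ is
uniquely written as
\begin{equation}\label{split}
\Phi=\varphi^\al\,1\wedge y_\al+\Phi',\qquad y_\al=\eta_{\al\beta}y^\beta,\quad\ord\Phi'\ge2 .
\end{equation}
We call $\varphi\in\R^n$ the \emph{translation part} of $\Phi$, because by (\ref{Du})
\begin{equation}\label{transl}
Z_{1\wedge y_\al}(f)=\frac{\p\hQ_f}{\p y^\al}.
\end{equation}

\begin{lem}\label{key}
Let $\ord\Phi\ge2$.
\begin{enumerate}
\item We have $\wt Z_\Phi(f)\ge2\ord f$. The linearization $Z'_\Phi$ of $Z_\Phi$ with respect
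to the lift does not lower the weight.
\item The expression $[\hQ_g,Z_\Phi(f)]-[\hQ_f,Z_\Phi(g)]$ is obtained from the commutators $B$
by a linear operator that depends on the lift and does not lower the weight.
\end{enumerate}
\end{lem}
\begin{prf}
Terms of weights $W_a,W_f,W_b$ in $q_a,\hQ_f,q_b$ give a term of weight $W_a+W_f+W_b-4$ in
$q_a*\Omega_{f,b}$. Here $W_a+W_b\ge4$, since $\ord\Phi\ge2$. We may assume $W_f\ge4$, because
the terms of lower weight in $\hQ_f$ are linear and act by zero. So the total weight is at
least each of $W_a,W_f,W_b$. This proves 1.

For 2, apply the derivation $D_g$ to (\ref{bil}), use (\ref{cur}), and antisymmetrize in $f,g$.
The terms that contain two currents are
$$
\int\big(\p\Omega_{g,a}*\Omega_{f,b}+\p\Omega_{f,b}*\Omega_{g,a}
-\p\Omega_{f,a}*\Omega_{g,b}-\p\Omega_{g,b}*\Omega_{f,a}\big).
$$
They cancel in pairs, since $\int\p A*C=-\int\p C*A$. What remains is
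$$
\int\big(\sigma B(g,a)*\Omega_{f,b}-\sigma B(f,a)*\Omega_{g,b}+q_a*\Theta_b\big)
-(a\leftrightarrow b),
$$
where $\Theta_b=D_g\Omega_{f,b}-D_f\Omega_{g,b}$. The element $\Theta_b$ has no derivative-free
part, so $\Theta_b=\p^-\p\Theta_b$. By (\ref{cur}) this gives
$$
\Theta_b=\p^-\big(D_{B(g,f)}\,q_b-D_g\,\sigma B(f,b)+D_f\,\sigma B(g,b)\big).
$$
Every term is now linear in $B$, and the weights are estimated as in 1.
\end{prf}

\begin{dfn}
A cocycle of the classical formal hierarchy $Q$ is a continuous linear map $Z$ from $\HH_v/\R$
to the elements of degree $0$ in $\F_\infty[[\ve^2]]$ such that $\wt Z(f)\ge2\ord f$ and
$[Q_f,Z(g)]=[Q_g,Z(f)]$.
\end{dfn}

The velocity of a path of formal hierarchies is a cocycle. By Lemma \ref{key}, so is $Z_\Phi$
when $\ord\Phi\ge2$.

\section{Computation of the cocycles and the proof of the main theorems}\label{sec-4}

We first work at a single point, with the classical operations.

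\begin{thm}\label{coc}
Every cocycle of a non-degenerate formal hierarchy can be written in exactly one way as
\begin{equation}\label{dec}
Z(f)=Z_\Phi(f)+[X,Q_f]+Q_{Tf},
\end{equation}
where $\ord\Phi\ge2$, the functional $X\in\F_\infty[[\ve^2]]$ has degree $-1$, and $T$ is an
operator on $\HH_v/\R$ that does not lower the order. If the hierarchy and the cocycle depend
smoothly on parameters, then so do $\Phi$, $X$ and $T$.
\end{thm}

The main case is that of $n$ uncoupled KdV hierarchies, where $a_{i,k}=(w^i)^k/k!$ and
$Q_{a_{i,k}}=H_{i,k}$. The next three lemmas concern this case. We say that $Z$ has
\emph{level} $N$ if each $Z(a_{i,k})$ is homogeneous of weight $2k+N$. The level is even and
non-negative. The cocycle $Z_{a\wedge b}$ has level $2(\ord a+\ord b-2)$, and $[X,\cdot\,]$ has
level $\wt X-3$. Note that $X$ has an odd number of derivatives. So it has no components with
$\rho=1$, and its weight is at least $5$.

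If a density $q_a$ is changed by $\p A$, then $\Omega_{f,a}$ changes by $D_fA$, and
$Z_{a\wedge b}(f)$ changes by $[\int Aq_b,Q_f]$. This only shifts $X$ in (\ref{dec}). So we may
assume that the density of $H_{i,k}$ involves only $w^i$, and that its part with the fewest
fields has type $e_i$ for $k=1$ and type $2e_i$ for $k\ge2$.

We call the cocycles $Z_{1\wedge a_{i,k}}$, $k\ge2$, \emph{boosts}, and the cocycles
$Z_{a\wedge b}$ with non-constant basis elements $a\neq b$ \emph{proper}. The part of a proper
cocycle with the fewest fields has a single type, the sum of the types attached to $a$ and $b$.
This type has $\rho=2$.

Let $\pi_f\in\F_m$ be the multiplier by which the quadratic part of $Q_f$ acts. The components
$\gamma(f)\in\F_m$ of a cocycle that have the fewest fields satisfy
\begin{equation}\label{lco}
\pi_f\,\gamma(g)=\pi_g\,\gamma(f).
\end{equation}
The types with $\rho=2$ are
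$$
e_i+e_j,\quad e_i+2e_j,\quad 2e_i+2e_j\quad(i\ne j),\qquad 3e_i,\quad 4e_i .
$$
Put $f_m=a_{i,2}$ in the first three cases and $f_m=a_{i,3}$ in the last two. Then $\pi_{f_m}$
generates $I_m$. We call the class of $\gamma(f_m)$ in $\F_m/I_m$ the \emph{residue} of $\gamma$.

\begin{lem}\label{l1}
Let $\gamma$ satisfy (\ref{lco}). If $\rho(m)\ge3$, or if $\rho(m)=2$ and the residue vanishes,
then $\gamma(f)=\pi_fY$ for a unique $Y\in\F_m$.
\end{lem}
\begin{prf}
By (\ref{lco}) we have $\gamma(f)=\pi_fY$ for a unique $Y$ in the field of fractions of $\F_m$,
and $YI_m\subset\F_m$. If $\rho\ge3$, then by (\ref{ci}) the ideal $I_m$ contains two coprime
elements, so $Y\in\F_m$. If $\rho=2$, then $Y=\gamma(f_m)/\pi_{f_m}$, which lies in $\F_m$ when
the residue vanishes.
\end{prf}

\begin{lem}\label{l2}
The residues of the proper cocycles of level $N$ are linearly independent. They span a subspace
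of codimension $n$ in the level $N$ part of $\bigoplus_{\rho(m)=2}\F_m/I_m$.
\end{lem}
\begin{prf}
The quadratic part of $H_{i,l+2}$ has the symbol $\xi^{2l}$ up to a non-zero factor, where the
two variables are $\xi,-\xi$.

Let $a$ and $b$ be powers of $w^i$ and $w^j$ with $i\ne j$, and let $f=a_{i,2}$. Then
$\Omega_{f,b}=0$ and $\Omega_{f,a}=\pm q_a$, so $Z_{a\wedge b}(f)=\mp\int q_aq_b$. In this case
$\F_m/I_m=\F_{m_ie_i}\otimes\F_{m_je_j}$, and the residue is the product of the two symbols.
These products form a basis.

Let $a,b$ be powers of the same variable $w^i$, and let $f=a_{i,3}$. The linearized flow is a
multiple of $w_t=w_3$. For a set $A$ of variables put $\tau(A)=\sum_A\xi^3/\sum_A\xi$. Up to a
non-zero factor, the lowest part of $Z_{a\wedge b}(f)$ has the symbol
$$
\sum_{A\sqcup C}q_a(A)\,q_b(C)\,\big(\tau(C)-\tau(A)\big),
$$
where the sum runs over the splittings of the variables into two sets of the appropriate sizes.
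Reduction modulo $I_m$ is restriction to the points $(\xi,-\xi,0)$ or $(\xi,-\xi,\zeta,-\zeta)$.
At these points $\tau(A)=\tau(C)$ whenever $\sum_A\xi\ne0$. Also $\tau(\{0\})=0$ and
$\tau(\{\xi,-\xi\})=3\xi^2$. So, up to non-zero factors, the residues are
$$
\xi^{2l+2}\quad\text{for } w^i\wedge a_{i,l+2},\qquad
(\xi^2-\zeta^2)(\xi^{2l}\zeta^{2l'}-\xi^{2l'}\zeta^{2l})\quad\text{for } a_{i,l+2}\wedge a_{i,l'+2}.
$$

The first family is a basis of $\F_{3e_i}/I_{3e_i}=\R[\xi^2]$ except for the constant, which has
level $0$. The ring $\F_{4e_i}/I_{4e_i}$ consists of the symmetric polynomials in
$\xi^2,\zeta^2$, and the second family is a basis of those that vanish for $\xi^2=\zeta^2$. This
leaves one dimension in each level $N\ge2$. Thus exactly one dimension is missing for each $i$
and each $N$.
\end{prf}

Let $E_N$ be the span of the proper cocycles and of the cocycles $[X,Q_f]$ and $Q_{Tf}$ of level
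$N$.

\begin{lem}\label{l3}
The $n$ boosts $Z_{1\wedge a_{i,l+2}}$ of level $N=2l$ are linearly independent modulo $E_N$.
\end{lem}
\begin{prf}
Fix $i$ and a soliton of the KdV equation with the Hamiltonian $H_{i,3}$. For a cocycle $Z$ of
level $2l$ define a number $\chi_i(Z)$ as follows. Take $Z(a_{i,3})$, put $w^j=0$ for $j\ne i$,
subtract the multiple of $H_{i,l+3}$ that has the same quadratic part, and evaluate the result on
the soliton.

The number $\chi_i$ vanishes on the cocycles $Q_{Tf}$. After the restriction to $w^j=0$, the
functional $[X,H_{i,3}]$ has no quadratic part. It is a time derivative, so it vanishes on a
travelling wave. The value of a proper cocycle has no quadratic part after the restriction either.
On a soliton each current $\Omega_{a_{i,3},b}$ is the same constant multiple of $q_b$, so
(\ref{bil}) vanishes there. Hence $\chi_i(E_N)=0$. Clearly $\chi_i$ also vanishes on
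$Z_{1\wedge a_{j,l+2}}$ for $j\ne i$.

It remains to evaluate $\chi_i$ on the $i$-th boost. Let $L_l$ be the multiple of $H_{i,l+2}$
whose linearized flow is $w_t=w_{2l+1}$. Up to a non-zero factor, the boost takes the value
$\int\Omega$ on $a_{i,3}$, where $\Omega$ is the current of the density of $L_l$ under the flow of
$L_1$. Since $\tau(\{\xi,-\xi\})=3\xi^2$, the functional $\int\Omega$ has the same quadratic part
as $3L_{l+1}$.

The solitons have the form $\theta^2W(\theta x)$ with tails $e^{-\theta|x|}$. The flow of $L_l$
acts on them as $\theta^{2l}\p$, as one sees from the tails. Hence along this family
$dL_l=\theta^{2l}dL_0$, and $L_0=C\theta^3$ with $C\ne0$. It follows that
$L_l=3C\theta^{2l+3}/(2l+3)$ and $\int\Omega=\theta^2L_l$. Therefore
$$
\int\Omega-3L_{l+1}=3C\theta^{2l+5}\Big(\frac1{2l+3}-\frac3{2l+5}\Big)\ne0,
$$
and the lemma is proved.
\end{prf}

\begin{prfof}{Theorem \ref{coc}}
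Consider first the uncoupled KdV hierarchies, and filter the cocycles of level $N$ by the least
number of fields in their values. The lowest components of a cocycle can be removed modulo $E_N$
in the following way. Those with $\rho=1$ are removed by some $Q_{Tf}$. Those with $\rho\ge3$, and
those with $\rho=2$ and zero residue, are removed by some $[X,Q_f]$, by Lemma \ref{l1}. By Lemma
\ref{l2}, proper cocycles remove all residues except for $n$ dimensions in total.

The filtration is finite. Indeed, with more than four fields we have $\rho\ge3$, and the element
$Y$ of Lemma \ref{l1} has weight $N+3$, which bounds the number of its fields. So $E_N$ has
codimension at most $n$ in the space of cocycles of level $N$. By Lemma \ref{l3} the boosts span a
complement. This proves the existence of (\ref{dec}).

Now suppose that the right-hand side of (\ref{dec}) is zero. By Lemma \ref{l3}, $\Phi$ contains no
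boosts. The proper cocycles and $[X,Q_f]$ have no components with $\rho=1$, so $T=0$. Among the
types of the components of $X$ and the lowest types of the proper cocycles occurring in $\Phi$,
choose a type $m$ with the fewest fields. Take the component of type $m$ of the identity. Its
residue shows that $\Phi$ has no terms of this type, by Lemma \ref{l2}. Then $X$ has none either,
since $\F_m$ is a domain. Hence $\Phi=0$ and $X=0$.

For a general hierarchy, Proposition \ref{lead} shows that the part of lowest level of a cocycle is
a cocycle of the uncoupled KdV hierarchies. Decompose it, subtract the corresponding expression
(\ref{dec}) formed with $Q$, and continue with the next level. Uniqueness follows by taking the part
of lowest level of the triple $(\Phi,X,T)$.

On each level $\Phi$ and $X$ have finitely many components, and $T$ is read off from the
derivative-free part of (\ref{dec}). They solve an injective linear system with smooth coefficients,
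so they depend smoothly on parameters.
\end{prfof}

We turn to Theorem \ref{main2}. Put the given point at the origin, and shrink $U$ to a ball on which
the hierarchy is non-degenerate. For $0<s\le1$ the substitution
$$
u\mapsto su,\qquad\ve^2\mapsto s\ve^2
$$
multiplies the Poisson bracket by a constant, so it turns $Q$ into another Hamiltonian hierarchy on
$U$. Denote its formal hierarchy at $v$ by $(\HH_{s,v},Q)$. The basis of $\HH_{s,v}$ and the
corresponding Hamiltonians are obtained from those of $\HH_{sv}$ by the substitution $y\mapsto sy$,
$\ve^2\mapsto s\ve^2$ and division by $s^k$. Thus a term of weight $2l$ in $Q_{a_{i,k}}$ is multiplied
by $s^{l-k}$.

By Proposition \ref{lead} the family extends smoothly to $s=0$. There it is independent of $v$ and
consists of the uncoupled KdV hierarchies attached to the origin. At $s=1$ it is the family of Taylor
expansions of the given hierarchy.

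From now on all objects are smooth sections over an open part of $[0,1]\times U$. The operators
$$
\nabla_\al=\frac{\p}{\p v^\al}-\frac{\p}{\p y^\al}
$$
commute with each other and with $\p_s$, $\p$, $\p^-$ and $\sigma$. They are derivations of the
operations (\ref{ops}). A series $F(v,y)$ is killed by all $\nabla_\al$ if and only if it is the Taylor
series at $v$ of the function $F(\,\cdot\,,0)$.

Up to any given order, a section $h$ of $\HH_{s,v}$ with $s>0$ is locally a combination of Taylor series
of solutions. So $\nabla_\al h$ is again a section, and
\begin{equation}\label{clflat}
\nabla_\al Q_h=Q_{\nabla_\al h}.
\end{equation}
By continuity both statements hold at $s=0$ as well. For a family of lifts, the failure of
(\ref{clflat}) is measured by
$$
G_\al(h)=\nabla_\al\hQ_h-\hQ_{\nabla_\al h}.
$$
This expression is linear in $h$ over the functions of $(s,v)$. It vanishes for affine $h$ and has no
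derivative-free part.

The only ingredient of (\ref{bil}) that is not compatible with $\nabla_\al$ is the normalization of
$\Omega^0$. The difference
$\nabla_\al\Omega^0_{f,b}-\Omega^0_{\nabla_\al f,b}-\Omega^0_{f,\nabla_\al b}$ is killed by $\p$, so it
is independent of $y$, and it is zero if $\ord b\ge2$. Adding a constant to $\Omega_{f,b}$ adds a
multiple of $\hQ_a$ to $Z_{a\wedge b}(f)$. The Leibniz rule therefore gives
\begin{equation}\label{leib}
\nabla_\al\big(Z_\Phi(h)\big)\equiv Z_\Phi(\nabla_\al h)+Z_{\nabla_\al\Phi}(h)+Z'_\Phi[G_\al](h)
\quad\bmod\hQ(\HH_{s,v}).
\end{equation}

\begin{lem}\label{l4}
There are smooth sections $\Phi$ and $X$ over $[0,1]\times U$, with $X$ of degree $-1$, such that
$\nabla_\al\Phi=0$, $\nabla_\al X=0$, and classically
\begin{equation}\label{vel}
\p_sQ_h\equiv Z_\Phi(h)+[X,Q_h]\quad\bmod Q(\HH_{s,v})
\end{equation}
for every section $h$. They can be chosen so that the translation part $\varphi(s,v)$ of $\Phi$ vanishes
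at $v=0$.
\end{lem}
\begin{prf}
Write $\Phi$ as in (\ref{split}). By (\ref{transl}) and (\ref{clflat}), the condition (\ref{vel}) is
equivalent to
\begin{equation}\label{clode}
\Big(\p_s-\varphi^\beta\frac{\p}{\p v^\beta}\Big)Q_a=Z_{\Phi'}(a)+[X,Q_a]+Q_{Ta}
\end{equation}
for all basis sections $a=a_{i,k}$ and some operator $T$. The derivative-free part shows that $T$ does
not lower the order. For each $\varphi\in\R^n$ the left-hand side is a cocycle, so by Theorem \ref{coc}
there is exactly one solution $(\Phi',X,T)$. Hence the solutions $(\Phi,X)$ of (\ref{vel}) form a smooth
affine bundle $\mathcal S$ of rank $n$. It is modelled on the vector bundle $\mathcal S_0$ of pairs with
$Z_\Phi(h)+[X,Q_h]\equiv0$.

Apply $\nabla_\al$ to (\ref{vel}), and use (\ref{clflat}) and the classical version of (\ref{leib}), in
which $G_\al=0$. We find that $\nabla_\al$ maps sections of $\mathcal S$, and sections of $\mathcal S_0$,
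to sections of $\mathcal S_0$. So $\nabla$ is a connection on $\mathcal S$ in the $v$-directions. It is
flat because the $\nabla_\al$ commute. Since $U$ is a ball, for each $s$ there is a unique horizontal
section with $\varphi(s,0)=0$, and it depends smoothly on $s$.
\end{prf}

Fix these $\Phi$, $X$ and the operator $T$ in (\ref{clode}). Call the solutions of
$dv/ds=-\varphi(s,v)$ \emph{characteristics}. The line $v=0$ is one of them. So those that start in a
small ball at $s=0$ exist up to $s=1$, and they sweep out an open neighbourhood $\Sigma$ of
$[0,1]\times\{0\}$ in $[0,1]\times U$. On $\Sigma$ we impose the equation (\ref{clode}) with the same
coefficients but with the quantum operations:
\begin{equation}\label{qode}
\Big(\p_s-\varphi^\beta\frac{\p}{\p v^\beta}\Big)\hQ_a=Z_{\Phi'}(a)+[X,\hQ_a]+\hQ_{Ta}.
\end{equation}
As the initial value $\hQ_{a_{i,k}}$ at $s=0$ we take the functional $\hat H_k$ of Proposition
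\ref{qkdv} in the variable $w^i$, with the constant $\kappa_i$.

\begin{lem}\label{l5}
This initial value problem has a solution on $\Sigma$ which is a smooth family of lifts, and
$[\hQ_f,\hQ_g]=0$ for all $f,g$.
\end{lem}
\begin{prf}
Along each characteristic (\ref{qode}) is a system of ordinary differential equations. Its right-hand
side has degree $0$, and has weight at least $2\ord a$ by Lemma \ref{key}. For $\ord a=1$ the equation
is satisfied by $\hQ_a=\int a$.

Modulo $\hbar$ the system is solved by $Q$. At the order $\hbar^j$, $j\ge1$, it is a linear inhomogeneous
system for the coefficients of $\hbar^j$, with a source determined by the lower orders. Its linear part
does not lower the weight, by Lemma \ref{key} and because $\wt X\ge5$. There are only finitely many
unknowns of weight $\le W$, since $\wt\hQ_{a_{i,k}}\ge2k$. So every truncation is a finite-dimensional
linear system. Its solution exists for all $s\in[0,1]$ and depends smoothly on the characteristic. This
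gives the family of lifts.

Along a characteristic, the commutators of the basis sections satisfy
\begin{align*}
\frac{d}{ds}B(f,g)={}&[Z_{\Phi'}(f),\hQ_g]+[\hQ_f,Z_{\Phi'}(g)]\\
&+[X,B(f,g)]+B(Tf,g)+B(f,Tg).
\end{align*}
By the second part of Lemma \ref{key}, this is a homogeneous linear system for $B$ that does not lower
the weight. Its truncations are again finite-dimensional. Since $B=0$ at $s=0$, we have $B=0$ on
$\Sigma$.
\end{prf}

\begin{lem}\label{l6}
The solution satisfies $G_\al=0$ on $\Sigma$.
\end{lem}
\begin{prf}
At $s=0$ this follows from the relation $\p\hat H_{k+1}/\p u=\hat H_k$. For a section $h$ put
$$
\mathcal E(h)=\p_s\hQ_h-Z_\Phi(h)-[X,\hQ_h]-\hQ_{g(h)},
$$
where $g(h)\in\HH_{s,v}/\R$ is chosen to cancel the derivative-free part. This is possible by
(\ref{vel}). For a basis section $a$ we have $Ta=g(a)-\varphi^\beta\nabla_\beta a$. By (\ref{transl}),
the equation (\ref{qode}) therefore takes the form
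\begin{equation}\label{E}
\mathcal E(h)=\varphi^\beta G_\beta(h).
\end{equation}
Both sides are linear over the functions of $(s,v)$, so (\ref{E}) holds for all sections $h$.

Apply $\nabla_\al$ to (\ref{E}), and subtract (\ref{E}) for the section $\nabla_\al h$. On the left we use
(\ref{leib}) and $\nabla_\al\Phi=0$, $\nabla_\al X=0$. The result is
$$
\p_s\big(G_\al(h)\big)-Z'_\Phi[G_\al](h)-[X,G_\al(h)]-G_\al(g(h))
$$
plus an element of $\hQ(\HH_{s,v})$. This element is zero, because no other term has a derivative-free
part. On the right we use that $\nabla_\al(G_\beta(h))-G_\beta(\nabla_\al h)$ is symmetric in $\al,\beta$,
and obtain
$$
\frac{\p\varphi^\beta}{\p v^\al}\,G_\beta(h)
+\varphi^\beta\Big(\nabla_\beta\big(G_\al(h)\big)-G_\al(\nabla_\beta h)\Big).
$$

By (\ref{transl}) we have $Z'_\Phi[G_\al]=\varphi^\beta\,\p G_\al/\p y^\beta+Z'_{\Phi'}[G_\al]$. So the
derivatives in $y$, which lower the weight, cancel between the two sides. For basis sections $a$ we arrive
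at
$$
\Big(\p_s-\varphi^\beta\frac{\p}{\p v^\beta}\Big)G_\al(a)
=Z'_{\Phi'}[G_\al](a)+[X,G_\al(a)]+G_\al(Ta)+\frac{\p\varphi^\beta}{\p v^\al}\,G_\beta(a).
$$
Along each characteristic this is a homogeneous linear system that does not lower the weight. Since
$\wt G_\al(a_{i,k})\ge2k-2$, its truncations are finite-dimensional. Hence $G_\al=0$.
\end{prf}

\begin{prfof}{Theorem \ref{main2}}
Put $s=1$, and let $U'$ be the corresponding slice of $\Sigma$. It is a neighbourhood of the origin. For
$h\in\HH$, the Taylor series $h_v$ form a section killed by all $\nabla_\al$. By Lemma \ref{l6} the section
$\hQ_{h_v}$ is killed by all $\nabla_\al$ too, and so is its density $q_{h_v}$. Hence $q_{h_v}$ is the Taylor
series at $v$ of an element $q_h\in\A[[\ve^2,\hbar]]$ of degree $0$, with coefficients smooth on $U'$.

Put $\hQ_h=\int q_h$. Then $\hQ_h$ is linear in $h$ and equals $Q_h$ modulo $\hbar$. By Lemma \ref{l5} the
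density $\sigma[\hQ_f,\hQ_g]$ has zero Taylor series at every point of $U'$. So $[\hQ_f,\hQ_g]=0$.
\end{prfof}

\begin{prfof}{Theorem \ref{main1}}
Work on a small box in the canonical coordinates $r^i$. Let $u^\al$ be flat coordinates of the first metric,
and let $d_1,d_2$ be the Schouten brackets with $\omega_1,\omega_2$. The Poisson cohomology of $\omega_1$
vanishes in positive degrees \cite{Ge,DMS}. We also use the following results of \cite{LZ,DLZ,CPS}.
\begin{itemize}
\item[(a)] Every deformation is Miura equivalent to a pair $(\omega_1,\tilde\omega_2)$, where
$\tilde\omega_2=\omega_2+\ve^2d_1d_2I+O(\ve^4)$ is even in $\ve$ and
$I=\sum_i\int c_i(r^i)\,r^i_x\log r^i_x$.
\item[(b)] If a vector field $Y$ has $2g+1\ge3$ derivatives and $d_1d_2Y=0$, then $Y=d_1A+d_2C$ for some local
functionals $A,C$ with $2g$ derivatives.
\item[(c)] If a vector field has $d\ge2$ derivatives and is killed by $d_1$ and $d_2$, then it is zero.
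\end{itemize}

We recall how the hierarchy is obtained, cf.\ \cite{DLZ3}. It consists of the functionals (\ref{hier}) with
$[\tilde\omega_2,d_1Q_h]=0$. For $h\in\HH$ the flow of $\int h$ is Hamiltonian for both metrics, because they
have the same symbols $\Gamma^i_{ij}$, $i\neq j$ \cite{Ts}. So the equation holds at $\ve=0$. Suppose that its
left-hand side is $\ve^{2g}R+\cdots$. Then $d_1R=d_2R=0$. Hence $R=d_1Y$, and $R=d_1d_2C$ by (b). Adding
$\ve^{2g}C$ to $Q_h$ removes the error. By (c) the functional $Q_h$ is unique, hence linear in $h$. The vector
field of the Poisson bracket of $Q_f$ and $Q_g$ is bihamiltonian and is $O(\ve^2)$, so this bracket vanishes by
(c). Thus $Q$ is a Hamiltonian hierarchy.

By (a), the deformation is generated at the order $\ve^2$ by the Hamiltonian vector field of $\pm I$. So
$Q_h^{[1]}$ is, up to sign, the derivative of $I$ along the flow $r^i_t=V^ir^i_x$ of $\int h$. Integration by
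parts gives
$$
Q^{[1]}_h=\pm\sum_i\int c_i(r^i)\,r^i_x\,\p_xV^i .
$$
If $h$ has the lowest term $(w^i)^3/6$, then $V^i=\pm w^i+O(|w|^2)$ and $V^j=O(|w|^2)$ for $j\ne i$. Therefore
$\kappa_i=\pm c_i\,\p r^i/\p w^i$ at the given point, which is non-zero. Theorem \ref{main2} now applies.

Finally, take another bracket of the pencil as the first one. The Hamiltonians $Q_h$ do not change, since
their defining equation is invariant under a change of basis in the pencil. Where the new first metric is
non-degenerate, the central invariants are multiplied by non-vanishing functions \cite{DLZ}. So the same
argument applies.
\end{prfof}

\section{Some examples}\label{sec-5}

Let $n=1$ and $\eta=1$. Then $\HH$ consists of all functions of $u$. The flow of $\int f$ sends
$\int A(u)u_x^2$ to $\int Af'''u_x^3$. Together with (\ref{anom}), this shows that every quantization begins with
$$
\hQ_h=\int\Big(h+\big(\ve^2\kappa(u)+\hbar\,b(u)\big)h'''u_x^2-\frac{\hbar}{24}\,h''''u_x^2+\cdots\Big)
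$$
for some function $b$, where the dots stand for terms with at least four derivatives. In particular the quantum
corrections can never be omitted. For the pencil with the metrics $1$ and $u$, the function $\kappa$ is a
constant multiple of the central invariant. Theorem \ref{main1} says that, for a suitable $b$, the series can be
continued to all orders near any point where $c(u)\ne0$.

The Camassa--Holm hierarchy has $c(u)=-u/24$ in the normalization of \cite{LZ}. Its two-component generalization,
introduced there, has $c_i=-(r^i)^2/24$. These invariants are not constant. Theorem \ref{main1} quantizes the first
hierarchy near every point $u\ne0$, and the second near every point where $r^1,r^2$ are distinct and non-zero.

The central invariants of the Drinfeld--Sokolov hierarchy of an untwisted affine Lie algebra are non-zero constants
\cite{DLZ2}. For the types $B_n$, $C_n$, $F_4$ and $G_2$ they are not all equal. For instance, for $B_2$ they are
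$-\frac16$ and $-\frac1{12}$ in the normalization of \cite{LZ}. These hierarchies are thus quantized with respect to
their first bracket near every semisimple point. At points with complex canonical coordinates one uses the holomorphic
version of Theorem \ref{main1}, whose proof is the same.

\section{Concluding remarks}

We have shown that the hierarchies classified by central invariants remain integrable after quantization wherever these
invariants do not vanish. Two questions are left open.
\medskip

\noindent{\em Remark 1.} Non-degeneracy is used in Proposition \ref{lead} and Theorem \ref{coc}, where the linearized KdV
flows must act by non-zero multipliers. The coefficients of our quantization may therefore become singular when a central
invariant tends to zero. On the other hand, Corollary 1.3 shows that there is no obstruction when all of them vanish
identically. This suggests the following statement, which we have not proved.

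\begin{cjt}
The conclusion of Theorem \ref{main1} holds for arbitrary central invariants.
\end{cjt}

The first case to decide is the Camassa--Holm hierarchy at $u=0$.
\medskip

\noindent{\em Remark 2.} A quantization is in general not unique. For example, the substitution
$\ve^2\mapsto\ve^2+t\hbar$ with a constant $t$ turns one quantization into another. The quantization constructed above is
obtained from the quantum KdV hierarchy using classical data only, namely the sections $\Phi$ and $X$. We do not know
whether its class under quantum Miura transformations is independent of the base point. Such independence would be the
natural route to a global quantization on the whole non-degenerate locus.

\end{document}
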